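\documentclass[reqno,12pt]{amsart}
\usepackage[body={17cm,21cm}]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ASL}{\mathrm{ASL}}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Strong approximation for surfaces of Markoff type]{Strong approximation for almost all cubic surfaces of Markoff type}
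\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Colliot-Th\'el\`ene, Wei and Xu showed that integral points on the Markoff surfaces $x^2+y^2+z^2-xyz=m$ never satisfy strong approximation. These surfaces form a line in the family of log K3 surfaces $x^2+y^2+z^2-xyz=ax+by+cz+m$. We prove that for $100\%$ of the members of this family, the smooth locus over $\Z$ satisfies strong approximation at all primes simultaneously. A key step is a lower bound for orbits of the Vieta involutions in characteristic $p$, which we deduce from Stickelberger's theorem.
\end{abstract}

\maketitle

\section{Introduction}

For $\theta=(a,b,c,m)\in\Z^4$, write $\cU_\theta\subset\mathbb A^3_\Z$ for the zero scheme of
\begin{equation}\label{eq}
F_\theta=x^2+y^2+z^2-xyz-ax-by-cz-m,
\end{equation}
and $U_\theta$ for its generic fibre. When $U_\theta$ is smooth, it is the complement of a triangle of lines in a smooth cubic surface, hence a log K3 surface. The Markoff surfaces are those with $a=b=c=0$. The Vieta involutions
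$$s_x:x\mapsto a+yz-x,\qquad s_y:y\mapsto b+xz-y,\qquad s_z:z\mapsto c+xy-z$$
generate a group $\Gamma$ of automorphisms of $\cU_\theta$.

Let $\cV_\theta\subset\cU_\theta$ be the open subscheme on which $\cU_\theta$ is smooth over $\Z$. If $U_\theta$ is smooth, this is another integral model of $U_\theta$, and $\cV_\theta(\Z_p)=\cU_\theta(\Z_p)$ whenever $\cU_\theta$ is regular above $p$. Following \cite{CTWX}, put
$$\cV_\theta(A_\Z)_\bullet=\pi_0(U_\theta(\R))\times\prod_{p<\infty}\cV_\theta(\Z_p).$$
The closure of $\cV_\theta(\Z)$ is contained in the Brauer-Manin set $\cV_\theta(A_\Z)_\bullet^{\rm Br}$. Equality would be the integral analogue of Skorobogatov's conjecture on K3 surfaces.

\medskip

Let us recall what is known.

(1) The integral Hasse principle holds for almost all Markoff surfaces, and fails for infinitely many (Ghosh and Sarnak \cite{GS}; see also Mishra \cite{Mi}).

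(2) On a Markoff surface with integral points everywhere locally, the integral points are not dense in $\prod_{p\notin S}\cU_\theta(\Z_p)$ for any finite set $S$. For $m\neq0,4$, they are therefore never dense in a non-empty Brauer-Manin set (Colliot-Th\'el\`ene, Wei and Xu \cite{CTWX}; see also Loughran and Mitankin \cite{LM}). Dao \cite{Dao} found Brauer-Manin obstructions to strong approximation in another thin subfamily of (\ref{eq}).

(3) For $\theta=0$ and every large prime $p$, the group $\Gamma$ is transitive on $\cV_\theta(\F_p)$ (Bourgain, Gamburd and Sarnak \cite{BGS}, Chen \cite{Ch1}). The same holds for all Markoff surfaces with $m\neq 4$, once some explicit small orbits are removed. This was proved by Martin \cite{Ma} for most primes, and by Chen \cite{Ch2}, using \cite{KN}, for all large ones.

(4) For general $\theta$, Kingsbury-Neuschotz \cite{KN} proved that one orbit contains all but $O(p^\varepsilon)$ points modulo $p$. He obtained transitivity for a set of primes of density one.

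(5) For general $\theta$ and a fixed prime $p$, the set $\cU_\theta(\Z_p)$ is a finite union of orbit closures (Cantat and Jang \cite{CJ}).

\medskip

Problem (D) of \cite{CTWX} asks how often the integral points are dense in the Brauer-Manin set. By (2), the answer on the Markoff line is ``never''. We show that the answer in the whole family is ``almost always''. Parameters are ordered by $|\theta|=\max(|a|,|b|,|c|,|m|)$.

\begin{thm}\label{main}
For all $\theta\in\Z^4$ outside a set of density zero, $\cV_\theta(\Z)$ is dense in $\cV_\theta(A_\Z)_\bullet$. In particular its closure is the Brauer-Manin set.
\end{thm}

No prime is left out. The set $\cV_\theta(A_\Z)_\bullet$ is non-empty for a proportion $70/81$ of the parameters (Lemma \ref{local}). For almost all of these, the theorem implies that for \emph{every} integer $N$, every solution of $F_\theta\equiv0\pmod N$ which is non-singular modulo the primes dividing $N$ lifts to a solution in integers.

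Singular solutions can be allowed at any fixed finite set of primes (Theorem \ref{final}). This gives:

\begin{cor}\label{hasse}
The schemes $\cU_\theta$ satisfy the integral Hasse principle for all $\theta$ outside a set of density zero.
\end{cor}

We do not prove Theorem \ref{main} with $\cU_\theta$ in place of $\cV_\theta$. Only a squarefree sieve estimate for the discriminant is missing; see Remark \ref{sqfree}.

\medskip

Since Theorem \ref{main} concerns all primes at once, a set of primes of density one is of no use for it. We need the following statement, proved in \S4.

\begin{thm}\label{modp}
There are a closed subscheme $\cZ\subset\mathbb A^4_\Z$ of codimension at least $2$ and a constant $p_0$ such that $\Gamma$ is transitive on $\cV_\theta(\F_p)$ for every prime $p\geq p_0$ and every $\theta\in\F_p^4\setminus\cZ(\F_p)$.
\end{thm}

By (4), it suffices to exclude small orbits. A point modulo $p$ is a local system on a sphere with four punctures, and Galois conjugation of local systems preserves the size of orbits. We compute that on a conic $x=\text{constant}$, conjugation is multiplication by a quotient of Jacobi sums. Unless the corresponding Hecke character has trivial infinity type, one small orbit thus produces at least $(p-1)/2$ points of the conic with small orbit, which is too many.

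The idea of bounding orbits through the arithmetic of covers is Chen's; in \cite{Ch2} he treats the Markoff line by stable reduction. Our formula is an \'etale counterpart of the quotient of Gamma values in Jimbo's asymptotics for Painlev\'e VI \cite{Ji}.

Theorem \ref{modp} implies that at the large primes a single integral orbit is dense. At the small primes there may be many orbit closures, and each must be shown to contain an integral point. This is done by a second moment argument, in the spirit of \cite{GS} and \cite{BLS}.

\bigskip

{\bf Notation} We write $G_K$ for the absolute Galois group of a field $K$, and $F_x,F_y,F_z$ for the partial derivatives of $F_\theta$. The notation $\cU_\theta,\cV_\theta$ is also used for $\theta$ in other rings. The fixed points of $\Gamma$ over a field are exactly the singular points. The group $\ASL_2=\mathbb G_a^2\rtimes \mathrm{SL}_2$ of affine maps of the plane is viewed inside $\mathrm{GL}_3$. The \emph{proportion} of parameters with a given property, which may depend on $H$, is the upper limit as $H\to\infty$ of their fraction among the $\theta\in\Z^4$ with $|\theta|\leq H$.

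\bigskip

{\bf Structure of the paper}

In \S2 we describe the conics on $U_\theta$. In \S3 we compute the Galois action, and in \S4 we prove Theorem \ref{modp}. Adelic closures of orbits are studied in \S5, and integral points are produced in \S6. The main theorem is proved in \S7. An appendix, \S8, deals with real components.

\section{The conic fibrations}

Put $T_x=s_zs_y$ and $T_y=s_zs_x$. The map $T_x$ fixes $x$, and acts on $(y,z)$ by the following element of $\ASL_2$:
$$(y,z)\mapsto\bigl(b-y+xz,\ c+bx-xy+(x^2-1)z\bigr).$$
Define
$$R_x(X)=(X^2-4)(X^2-aX-m)+bcX+b^2+c^2,$$
and define $R_y,R_z$ by symmetry. Since $R_x(\pm2)=(b\pm c)^2$, knowing $R_x$ amounts to knowing $a$, $m$, $(b+c)^2$ and $(b-c)^2$, provided $2$ is invertible. The next lemma is a direct computation.

\begin{lem}\label{conic}
{\rm (i)} Let $x=\ell+\ell^{-1}$ with $x^2-4$ invertible. Put $Y=y-\frac{2b+cx}{4-x^2}$ and $Z=z-\frac{2c+bx}{4-x^2}$. The fibre of $\cU_\theta$ over $x$ is the conic
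$$(Y-\ell Z)(Y-\ell^{-1}Z)=R_x(x)/(4-x^2),$$
and $T_x$ multiplies the two factors by $\ell^2$ and $\ell^{-2}$.

{\rm (ii)} Put $s=y-z$. The fibre over $x=2$ is $(b+c)y=s^2+cs+4-2a-m$, and $T_x$ acts on it by $s\mapsto s-(b+c)$. \qed
\end{lem}

Over a field, we call a value of $x$ \emph{ordinary} if $x\neq\pm2$ and $R_x(x)\neq0$. At most six values are not ordinary. On an ordinary fibre, $T_x^j$ has a fixed point only if $\ell^{2j}=1$. The same applies to the other coordinates. Note also that the sign change $(x,y,a,b)\mapsto(-x,-y,-a,-b)$ preserves $F_\theta$ and commutes with $\Gamma$.

\begin{lem}\label{local}
The set $\cV_\theta(\Z_p)$ is empty only if $p=3$ and $\theta\equiv0$, or $p=2$ and $\theta\equiv(0,0,0,1)$ or $(1,1,1,1)$. In these cases it is empty.
\end{lem}

\begin{proof}
By Hensel's lemma we may work modulo $p$. Let $p$ be odd. If $(a,b,c)\neq0$, we may assume $b+c\neq0$ after a permutation and a sign change. Then Lemma \ref{conic}(ii) gives smooth points. If $a=b=c=0$ and $m\neq0$, use the conic $z=0$. If $\theta=0$ and $p>3$, use $(3,3,3)$. The case $\theta=0$, $p=3$ and the case $p=2$ are checked by listing the points.
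\end{proof}

We now recall the interpretation of $U_\theta$ by traces (see \cite[\S2]{CL}). Let $k$ be an algebraically closed field of characteristic different from $2$. Let $A_1,\dots,A_4\in\mathrm{SL}_2(k)$ have product $1$ and traces $k_1,\dots,k_4$. Then $(\tr A_1A_2,\tr A_2A_3,-\tr A_1A_3)$ lies on $U_\theta$, where
\begin{equation}\label{fricke}
a=k_1k_2+k_3k_4,\quad b=k_1k_4+k_2k_3,\quad c=-k_1k_3-k_2k_4,\quad m=4-\sum k_i^2-\prod k_i .
\end{equation}
An irreducible quadruple is determined up to conjugacy by this point and the $k_i$. The pure mapping class group of the sphere with four punctures acts on the points as the group $\langle T_x,T_y\rangle$. These facts rest on polynomial identities over $\Z$, so they hold over $k$.

If $k_i=\alpha_i+\alpha_i^{-1}$, then
\begin{equation}\label{roots}
R_x(X)=\prod_{i=1}^4(X-t_i-t_i^{-1}),\qquad (t_1,\dots,t_4)=(\alpha_1\alpha_2,\ \alpha_1/\alpha_2,\ \alpha_3\alpha_4,\ \alpha_3/\alpha_4).
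\end{equation}
To check this, compare the three leading coefficients and the values at $\pm2$.

\begin{lem}\label{glue}
Let $\theta\in k^4$, and assume that $R_x$ has no triple root.

{\rm (i)} There are $k_i\neq\pm2$ satisfying (\ref{fricke}).

{\rm (ii)} Let $x=\ell+\ell^{-1}$ be ordinary. There are irreducible pairs $(A_1,A_2)$ and $(A_3,A_4)$, with traces $k_i$, such that $A_1A_2=(A_3A_4)^{-1}=\diag(\ell,\ell^{-1})$. Let $\rho_\xi$ be the quadruple obtained by conjugating $A_3,A_4$ by $\diag(\xi,1)$, and $P_\xi$ the corresponding point. Then $\xi\mapsto P_\xi$ is an isomorphism from $\Gm$ onto the fibre over $x$.
\end{lem}

\begin{proof}
(i) Order the roots of $R_x$ so that the first two are distinct and the last two are distinct. Choose $\alpha_i$ satisfying (\ref{roots}). Then $\alpha_i^2\neq1$, and (\ref{fricke}) gives the correct $a$, $m$ and $(b\pm c)^2$. Exchanging $k_1$ and $k_2$ changes the sign of $b+c$ alone. Negating $k_1$ and $k_2$ changes the signs of both $b+c$ and $b-c$. So the signs can be corrected.

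(ii) Since $\ell^2\neq1$, the conditions on $\tr A_1$ and $\tr A_2$ have a unique solution for the diagonal entries of $A_2$. Complete $A_2$ to a matrix of determinant $1$. It is not triangular, since otherwise $R_x(x)=0$ by (\ref{roots}). The same applies to $A_3$. Hence both pairs are irreducible, and $y(P_\xi)=y_0+y_1\xi+y_2\xi^{-1}$ with $y_1y_2\neq0$. The fibre is isomorphic to $\Gm$, and $y$ has degree $2$ on it. So $\xi\mapsto P_\xi$ has degree $1$.
\end{proof}

\section{Orbits modulo $p$ I, Jacobi sums}

Let $p\geq5$, and let $\F$ be an algebraic closure of $\F_p$. Fix a homomorphism $h\mapsto\bar h$ from the ring of algebraic integers in $\C$ onto $\F$. We use it to identify $\F^\times$ with the group of complex roots of unity of order prime to $p$.

\begin{defi}
A tuple $(\ell,t_1,\dots,t_4)$ of complex roots of unity is \emph{balanced} if, for each of its Galois conjugates, two of the numbers $\re t_i$ are strictly larger than $\re\ell$ and two are strictly smaller.
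\end{defi}

\begin{thm}\label{large}
Let $\theta\in\F^4$, and assume that $R_x=\prod(X-t_i-t_i^{-1})$ has no triple root. Let $P\in\cU_\theta(\F)$ have ordinary first coordinate $\ell+\ell^{-1}$, and let $n$ be the size of its $\Gamma$-orbit. If $(\ell,t_1,\dots,t_4)$ is not balanced, then
$$n^2+12\geq(p-1)/2 .$$
\end{thm}

The proof needs three lemmas. Let $\mathcal B=\mathbb P^1_\Q\setminus\{0,1,\infty\}$. Let $\Phi$ be its geometric fundamental group at the tangential base point $\overrightarrow{01}$ (see \cite[\S15]{De}), so that $\pi_1(\mathcal B)=\Phi\rtimes G_\Q$. It has standard generators with $\gamma_0\gamma_1\gamma_\infty=1$. Put
$$\mathcal M=\{(u,v)\in\mathcal B^2:uv\neq1\},\qquad \tau=uv:\mathcal M\to\mathcal B.$$
The fibre over $\tau$ is the $u$-line minus $\{\tau,0,1,\infty\}$. Give $\mathcal M$ the tangential base point defined by Puiseux series in $u,v$, on which $G_\Q$ acts through the coefficients. Topologically it is the region $0<u,v\ll1$, and it lies above $\overrightarrow{01}$. We get an exact sequence
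\begin{equation}\label{seq}
1\to\Pi\to\pi_1(\mathcal M)\to\Phi\rtimes G_\Q\to1,
\end{equation}
split over $G_\Q$, where $\Pi$ is the profinite fundamental group of the fibre. The image of $\Phi$ in $\mathrm{Out}(\Pi)$ is the closure of the pure mapping class group. By (\ref{seq}), it is normalised by $G_\Q$.

The first lemma is the simplest case of the description of Galois actions near a maximally degenerate curve; see \cite{IN}.

\begin{lem}\label{pants}
There are $G_\Q$-equivariant injections $j',j'':\Phi\to\Pi$ with $j'(\gamma_0)j''(\gamma_0)=1$, such that
$$g_1=j'(\gamma_1),\quad g_2=j'(\gamma_\infty),\quad g_3=j''(\gamma_1),\quad g_4=j''(\gamma_\infty)$$
are standard generators of $\Pi$, turning around $u=\tau,0,1,\infty$, with $g_1g_2g_3g_4=1$.
\end{lem}

\begin{proof}
The formula $v=\tau/u$ defines a morphism
$$\mathrm{Spec}\ \overline\Q[u,u^{-1},(1-u)^{-1}]((\tau))\to\mathcal M_{\overline\Q}.$$
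By Abhyankar's lemma, the source has fundamental group $\Phi\times\hat\Z(1)$, the second factor coming from the roots of $\tau$. The morphism is compatible with the Puiseux base points and with the action of $G_\Q$ on coefficients. The factor $\Phi$ maps into $\Pi$; call this map $j''$. Exchanging $u$ and $v$ gives $j'$.

Topologically, $j'$ and $j''$ are induced by the inclusions of the two pairs of pants $|v|\geq\sqrt\tau$ and $|u|\geq\sqrt\tau$ in the fibre over a small $\tau>0$. They are glued along the circle $|u|=|v|$, with opposite orientations. The remaining assertions follow from van Kampen's theorem.
\end{proof}

Let $N>2$ be prime to $p$, and let $K=\Q(\mu_N)$. For $s\in(\Z/N)^\times$, let $\sigma_s$ be the automorphism $\zeta\mapsto\zeta^s$ of $K$. Put $\beta(e^{2\pi ir})=r-\frac12$ for $0<r<1$, so that $\beta(\zeta^{-1})=-\beta(\zeta)$.

We say that a character $\psi:G_K\to\F^\times$ has \emph{type} $\nu:(\Z/N)^\times\to\Z$ if
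\begin{equation}\label{type}
\psi(\mathrm{Fr}_\pi)=\prod_s\overline{\sigma_s^{-1}(\pi)}^{\ \nu(s)}
\end{equation}
for every $\pi\equiv1\pmod{N^2}$ generating a prime ideal not dividing $p$. Here $\mathrm{Fr}_\pi$ is the geometric Frobenius.

Let $\kappa:\Phi\to\mu_N(\F)$ be a character whose values $\zeta_0,\zeta_1,\zeta_\infty$ on the generators all differ from $1$. It is invariant under $G_K$, so $G_K$ acts on the line $H^1(\Phi,\kappa)$.

\begin{lem}\label{jacobi}
This action has type $s\mapsto\frac12+\epsilon\,\bigl(\beta(\zeta_0^s)+\beta(\zeta_1^s)+\beta(\zeta_\infty^s)\bigr)$, where $\epsilon=\pm1$ is a universal sign, depending only on conventions.
\end{lem}

\begin{proof}
The line is the first cohomology group of $\mathcal B_{\overline\Q}$ with coefficients in the Kummer sheaf attached to a function $u^{n_0/N}(1-u)^{n_1/N}$. Since the three local monodromies are non-trivial, it agrees with the cohomology with compact supports. By the trace formula, $\mathrm{Fr}_\pi$ acts by the reduction of the Jacobi sum $-\sum_u\chi(u)^{n_0}\chi(1-u)^{n_1}$, where $\chi$ is the $N$-th power residue symbol modulo $\pi$ or, depending on conventions, its inverse.

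By Stickelberger's theorem, this sum generates the same ideal as $\prod_s\sigma_s^{-1}(\pi)^{\nu(s)}$, with $\nu$ as in the statement. By Weil's theorem \cite{We}, the two numbers are equal when $\pi\equiv1\pmod{N^2}$.
\end{proof}

\begin{lem}\label{hyper}
Let $\rho:\Phi\to\mathrm{SL}_2(\F)$ be a continuous representation with $\rho(\gamma_0)=\diag(\ell,\ell^{-1})$. Let $\alpha^{\pm1}$ and $\alpha'^{\pm1}$ be the eigenvalues of $\rho(\gamma_1)$ and $\rho(\gamma_\infty)$. Assume that $\ell,\alpha,\alpha'\in\mu_N\setminus\{\pm1\}$, and that the four products $\ell\alpha^{\pm1}\alpha'^{\pm1}$ differ from $1$. Then for $\sigma\in G_K$, the representation $\rho\circ\sigma$ is the conjugate of $\rho$ by $\diag(\psi(\sigma),1)$, where $\psi$ is a character of type
$$s\mapsto\epsilon\Bigl(\sum_{\pm,\pm}\beta\bigl((\ell\alpha^{\pm1}\alpha'^{\pm1})^s\bigr)-2\beta(\ell^{2s})\Bigr).$$
\end{lem}

\begin{proof}
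The hypothesis implies that $\rho$ is irreducible. We realise it by Euler's integral. Let $\kappa$ be the character of $\Pi$ whose values on the $g_i$ are
$$\kappa_1=\ell\alpha/\alpha',\quad\kappa_2=\ell\alpha'/\alpha,\quad\kappa_3=\alpha\alpha'/\ell,\quad\kappa_4=1/(\ell\alpha\alpha').$$
It extends to $\pi_1(\mathcal M_K)$ as the Kummer character of a function $(u-\tau)^{n_1/N}u^{n_2/N}(1-u)^{n_3/N}$. This function has a Puiseux expansion in $u,v$ with rational coefficients, so the extension is trivial on $G_K$. By (\ref{seq}), the group $\Phi\rtimes G_K$ acts on the plane $V=H^1(\Pi,\kappa)$. Since $\kappa(g_1g_2)=\ell^2\neq1$, the Mayer-Vietoris sequence gives an isomorphism
\begin{equation}\label{MV}
V\simeq H^1(\Phi,\kappa\circ j')\oplus H^1(\Phi,\kappa\circ j''),
\end{equation}
which is $G_K$-equivariant by Lemma \ref{pants}.

The loop $\gamma_0$ of the base has a lift to $\mathcal M$ with $v$ constant. This lift centralises $j'(\Phi)$, and $\kappa$ takes the value $\kappa_1\kappa_2$ on it. It also has a lift with $u$ constant, which centralises $j''(\Phi)$ and on which $\kappa$ is trivial. Hence $\gamma_0$ acts on the summands of (\ref{MV}) by $\ell^2$ and $1$. The same argument near $\tau=1$ and $\tau=\infty$ shows that $\gamma_1$ has the eigenvalues $\kappa_1\kappa_3=\alpha^2$ and $1$, and that $\gamma_\infty$ has the eigenvalues $\kappa_1^{-1}$ and $\kappa_4$.

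Twist $V$ by the character of $\Phi\rtimes G_K$ which is trivial on $G_K$ and sends $\gamma_0,\gamma_1,\gamma_\infty$ to $\ell^{-1},\alpha^{-1},\ell\alpha$. The local eigenvalues become those of $\rho$. So the twisted representation of $\Phi$ has the same character as $\rho$, and is isomorphic to it.

Thus $\rho$ extends to $\Phi\rtimes G_K$, and $G_K$ acts on the two coordinate axes as it does on the two summands of (\ref{MV}). Let $\psi$ be the quotient of these two characters. By Lemma \ref{jacobi}, its type is
$$\epsilon\bigl(\beta(\kappa_1^s)+\beta(\kappa_2^s)+\beta(\ell^{-2s})-\beta(\kappa_3^s)-\beta(\kappa_4^s)-\beta(\ell^{2s})\bigr),$$
which is the stated function.
\end{proof}

\begin{proof}[Proof of Theorem \ref{large}]
Choose $k_i=\alpha_i+\alpha_i^{-1}$ as in Lemma \ref{glue}, and $N$ such that $\ell$ and the $\alpha_i$ lie in $\mu_N$. Write $P=P_\xi$, and view $\rho_\xi$ as a representation of $\Pi$. Apply Lemma \ref{hyper} to $\rho_\xi\circ j''$, and, with $\ell^{-1}$ in place of $\ell$, to $\rho_\xi\circ j'$. This gives characters $\psi''$ and $\psi'$. With $\psi=\psi''/\psi'$, we obtain
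\begin{equation}\label{action}
\rho_\xi\circ\sigma\simeq\rho_{\psi(\sigma)\xi}\qquad(\sigma\in G_K).
\end{equation}
By (\ref{roots}), the type of $\psi$ is
$$\nu(s)=\epsilon\sum_{i=1}^4\bigl(\beta(\ell^st_i^s)+\beta(\ell^st_i^{-s})-\beta(\ell^{2s})\bigr)=\pm\frac12\sum_{i=1}^4\sgn(\re\ell^s-\re t_i^s).$$
For the last equality, one may invert $\ell^s$ and $t_i^s$ so that they have arguments $2\pi r$ and $2\pi r_i$ in $[0,\pi]$. The $i$-th bracket is then $\frac12\sgn(r_i-r)$. So $|\nu(s)|\leq2$ for all $s$. No sign in the sum vanishes, since $x$ is ordinary. As the tuple is not balanced, $\nu(s_0)\neq0$ for some $s_0$.

We bound the order of $\psi$ from below. Let $f$ be the order of $p$ modulo $N$, and $h$ a generator of $\F_{p^f}^\times$. Every ray class modulo $N^2p$ contains prime ideals. So we can choose $\pi$ in (\ref{type}) such that $\overline{\sigma_s^{-1}(\pi)}$ equals $h^{p^i}$ for $s=s_0p^{-i}$, and equals $1$ for all other $s$. Then $\psi(\mathrm{Fr}_\pi)=h^E$, with $E=\sum_{i=0}^{f-1}\nu(s_0p^{-i})p^i$. We have
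$$0<|E|\leq2(p^f-1)/(p-1),$$
so $\psi$ takes at least $(p-1)/2$ values.

We now bound the order from above. The orbit of the class of $\rho_\xi$ under the pure mapping class group has at most $n$ elements. It is also an orbit of the closure of this group, which $G_\Q$ normalises. So the orbit of $\rho_\xi\circ\sigma$ has the same size. By (\ref{action}), the point $P_{\psi(\sigma)\xi}$ is fixed by $T_y^j$ for some $1\leq j\leq n$. Its second coordinate is then either not ordinary, or of the form $\mu+\mu^{-1}$ with $\mu^{2j}=1$ and $\mu\neq\pm1$. This leaves at most $6+n^2/2$ values of $y$, hence at most $n^2+12$ values of $\psi(\sigma)$.
\end{proof}

\begin{rem}
For the Cayley cubic $\theta=(0,0,0,4)$ one has $(t_i)=(1,-1,1,-1)$, and every $\ell\neq\pm1$ gives a balanced tuple. This agrees with the existence of arbitrarily large finite orbits on that surface over $\C$.
\end{rem}

\section{Orbits modulo $p$ II, transitivity}

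\begin{lem}\label{balanced}
The points $(t_1,\dots,t_4)$ which occur in balanced tuples lie in a closed subset of $\Gm^4$ of dimension at most $2$.
\end{lem}

\begin{proof}
By Laurent's theorem \cite{La}, each irreducible component $C$ of the Zariski closure of the set of balanced tuples is a torsion translate of a subtorus of $\Gm^5$. Let $E$ be a cyclotomic field of definition of $C$, and put $C^1=C\cap(S^1)^5$.

Choose a sequence of balanced points of $C$ which meets each smaller torsion coset only finitely often. A character which is non-constant on $C$ sends these points to roots of unity of order tending to infinity. Its averages over their $G_E$-orbits therefore tend to $0$. By Weyl's criterion, balanced points are dense in $C^1$.

Suppose that the projection of $C$ to $\Gm^4$ has dimension at least $3$. We may assume that $(t_1,t_2,t_3)$ maps $C^1$ onto $(S^1)^3$. At balanced points, hence on all of $C^1$, we have
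$$\min_{i\leq3}\re t_i\leq\re\ell\leq\max_{i\leq3}\re t_i .$$
Take a point of $C^1$ with $t_1=t_2=t_3=1$. There $\ell=1$. Near this point, the arguments of $\ell,t_1,t_2,t_3$ are linear forms $r,r_1,r_2,r_3$ on the tangent space. The $r_i$ are independent, and
$$\min|r_i|\leq|r|\leq\max|r_i|.$$
Hence $r=\sum c_ir_i$, with $|\pm c_1\pm c_2\pm c_3|=1$ for all choices of signs. This gives $\sum|c_i|=1$ and, on averaging the squares, $\sum c_i^2=1$. So $r=\pm r_i$ for some $i$. Then no point of the neighbourhood is balanced, a contradiction.
\end{proof}

We use two known results. The first is a consequence of the classification of algebraic solutions of the sixth Painlev\'e equation.

\begin{thm}[Lisovyy and Tykhyy {\cite[Theorem 1]{LT}}]\label{LT}
The parameters $\theta\in\C^4$ for which $U_\theta(\C)$ contains a finite $\Gamma$-orbit with more than one point lie in a closed subset of dimension $2$.
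\end{thm}

Indeed, up to symmetry, their list consists of the fixed points, a two-parameter family of orbits of size $2$, one-parameter families of sizes $3$ and $4$, the orbits on the Cayley cubic, and $45$ isolated orbits.

Call $\theta$ \emph{degenerate} if $a=b$ and $4m+a^2=8c+16$, possibly after permuting $a,b,c$ and changing the signs of two of them.

\begin{thm}[Kingsbury-Neuschotz {\cite[Theorem 1.2]{KN}}]\label{KN}
For every large enough prime $p$ and every non-degenerate $\theta\in\F_p^4$, there is a $\Gamma$-orbit whose complement in $\cU_\theta(\F_p)$ has $O_\varepsilon(p^\varepsilon)$ elements. The threshold for $p$ is absolute, and the implied constant depends only on $\varepsilon>0$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{modp}]
In the space of monic quartics over $\Z$, let $\mathcal W$ be the Zariski closure of the set of polynomials $\prod(X-t_i-t_i^{-1})$ coming from balanced tuples. Let $\cZ\subset\mathbb A^4_\Z$ be the Zariski closure of the set of complex parameters satisfying at least one of the following conditions:

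(a) $\theta$ is degenerate, or $b=c=0$;

(b) one of $R_x,R_y,R_z$ has a triple root, or lies in $\mathcal W$;

(c) there is a finite orbit with more than one point.

\noindent The maps $\theta\mapsto R_x,R_y,R_z$ have finite fibres. So $\dim\cZ_\Q\leq2$, by Lemma \ref{balanced} and Theorem \ref{LT}.

Conditions (a) and (b) define closed subsets of $\mathbb A^4_\Z$. By Chevalley's theorem, the existence of a geometric orbit of size between $2$ and $6^3$ defines a constructible subset. The generic fibres of these subsets lie in $\cZ$, and therefore so do their fibres at all large primes.

Let $p$ be large and $\theta\in\F_p^4\setminus\cZ(\F_p)$. An orbit in $\cV_\theta(\F_p)$ has size $n\geq2$, hence $n>6^3$. So one of its points has an ordinary coordinate. Since (b) fails, Theorem \ref{large} applies after a permutation of the coordinates, and gives $n^2+12\geq(p-1)/2$. For $p$ large, the orbit must then be the one in Theorem \ref{KN}.
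\end{proof}

\section{Adelic closures of orbits}

We keep $\cZ$ as in \S4, and enlarge $p_0$ when needed. For $\theta\in\Z^4$ and $M\geq p_0$, put
$$\mathbf A_M=\pi_0(U_\theta(\R))\times\prod_{p\leq M}\cU_\theta(\Z_p),\qquad\mathbf A^M=\prod_{p>M}\cV_\theta(\Z_p).$$
The number of real components is bounded by an absolute constant $h_0$. We assume $p_0>\max(h_0,5)$.

\subsection{Large primes}

Let $\Gamma(e)$ be the normal subgroup of $\Gamma$ generated by $T_x^e$ and $T_y^e$. For the Markoff equation, elements of order $p$ were used to separate primes in \cite{MP}, and transitivity was lifted to $\Z_p$ in \cite{Ja}.

\begin{prop}\label{minimal}
Let $p\geq p_0$, let $e$ be prime to $p$, and assume that $\theta\bmod p$ is not in $\cZ$. Then every orbit of $\Gamma(e)$ in $\cV_\theta(\Z_p)$ is dense.
\end{prop}

\begin{proof}
Since $(b,c)\not\equiv(0,0)$, we may assume after a sign change that $b+c$ is a unit.

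(1) \emph{$\Gamma(e)$ is transitive on $\cV_\theta(\F_p)$.} By Lemma \ref{conic}(ii), the fibre $x=2$ is a smooth parabola, and its $p$ points form one cycle of $T_x^e$. So they lie in one $\Gamma(e)$-orbit $O$. By Theorem \ref{modp}, $\Gamma$ permutes the $\Gamma(e)$-orbits transitively. It is thus enough to show that $\Gamma$ stabilises $O$. This is clear for $s_y$ and $s_z$, which preserve the parabola.

On the parabola, $y$ is a quadratic polynomial in $s$. The polynomials $y-2$ and $y+2$ are coprime, and at most one has a double root. By the Weil bound, $y^2-4$ takes both a non-zero square value and a non-square value. By Lemma \ref{conic}(i), the corresponding points are fixed by $T_y^{(p-1)/2}$ and $T_y^{(p+1)/2}$ respectively. Both elements stabilise $O$, hence so do $T_y$ and $s_x$.

(2) \emph{If $x\equiv2\pmod p$, every orbit of $T_x^e$ is dense in the set of $\Z_p$-points of the fibre over $x$.} Substituting $z=y-s$ in $F_\theta$ gives a polynomial in $y$ which has degree one modulo $p$. So a point of the fibre is determined by $s$.

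The matrix of $T_x$ is $1+E$, with $E^3\equiv0\pmod p$. Since $p\geq7$, the entries of $T_x^n=\sum_j\binom njE^j$ are restricted power series in $n$ over $\Z_p$, of degree at most $2$ modulo $p$. By Lemma \ref{conic}(ii), the series $s(T_x^nP)$ reduces to $s(P)-(b+c)n$. By Hensel's lemma it maps $\Z_p$ onto $\Z_p$. Finally, $e\Z$ is dense in $\Z_p$.

(3) Let $Y$ be the closure of a $\Gamma(e)$-orbit. Choose a point of the parabola modulo $p$ at which $y$ is ordinary and $F_z=-2s-c$ is non-zero. Let $D\subset\cV_\theta(\Z_p)$ be its residue disc, on which $(x,y)$ are coordinates. Choose a lift $y_1=\mu+\mu^{-1}$ of $y$ with $\mu^{p^2-1}\not\equiv1\pmod{p^2}$. If one lift fails, adding $p$ to it gives one that works.

The $\Z_p$-points of the conic $y=y_1$ form a torsor under the norm one group of the \'etale algebra $\Z_p[\mu]/(\mu^2-y_1\mu+1)$. Those in $D$ form a torsor under the kernel of reduction. This kernel is isomorphic to $\Z_p$, and is topologically generated by $\mu^{2e(p^2-1)}$.

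By (1) and (2), $Y$ contains a point of $D$ with $y=y_1$. Applying powers of $T_y^e$, we see that it contains all such points. Their first coordinates run through $2+p\Z_p$, so $D\subset Y$ by (2). Then $Y=\cV_\theta(\Z_p)$ by (1).
\end{proof}

\begin{cor}\label{product}
Assume that $\theta\bmod p$ is not in $\cZ$ for any $p>M$. Then every closed $\Gamma$-stable subset of $\mathbf A_M\times\mathbf A^M$ has the form $Y\times\mathbf A^M$.
\end{cor}

\begin{proof}
Fix $r\geq1$. For a prime $p>M$, let $N_p=\prod_{q<p}q^r$, the product being over primes, and let $e_p=h_0!\cdot\#\ASL_2(\Z/N_p)$. Then $\Gamma(e_p)$ acts trivially on $\pi_0(U_\theta(\R))$ and on $\cU_\theta(\Z/N_p)$. Moreover $e_p$ is prime to $p$, since $p$ does not divide $q(q^2-1)$ for any prime $q<p$.

By Proposition \ref{minimal}, we can therefore move the $p$-component of a point into any class of $\cV_\theta(\Z/p^r)$, without changing its real component or its class modulo $N_p$. Do this for finitely many primes $p>M$, in increasing order. As $r$ is arbitrary, the closure of the orbit of $(P,P')$ contains $\{P\}\times\mathbf A^M$.
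\end{proof}

\subsection{Small primes}

Let $Q$ be an integer whose prime factors are at most $M$. A \emph{$Q$-cell} is a non-empty subset of $\mathbf A_M$ defined by fixing the real component and the class modulo $Q$. The following is a uniform version, for several primes, of the openness of orbit closures in \cite{CJ}.

\begin{prop}\label{small}
Given $M$ and $\varepsilon>0$, there is such an integer $Q$ with the following property. Outside a set of parameters of proportion at most $\varepsilon$, the surface $U_\theta$ is smooth and every closed $\Gamma$-stable subset of $\mathbf A_M$ is a union of $Q$-cells.
\end{prop}

\begin{proof}
Let $e=h_0!\prod_{p\leq M}\#\ASL_2(\Z/p^2)$, and fix $p\leq M$. At each $\Z_p$-point, the matrix of $T_x^e$ is congruent to $1$ modulo $p^2$. So $T_x^{en}=\exp(n\log T_x^e)$ is defined for $n\in\Z_p$, and $T_x^{en}P$ is analytic in $(n,\theta,P)$. Its derivative in $n$ at $0$ vanishes only if $T_x^eP=P$. The same holds for $T_y$.

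Let $\Theta_p\subset\Z_p^4$ be the set of $\theta$ for which $U_\theta$ is smooth and $\theta\notin\cZ(\Q_p)$. It is open and of full measure. Let $\theta\in\Theta_p$ and $P\in\cU_\theta(\Z_p)$. By condition (c) of \S4, the orbit of $P$ is infinite.

We claim that the orbit contains a point $\gamma P$ which is fixed by neither $T_x^e$ nor $T_y^e$, and at which $F_z\neq0$. One of the first two coordinates, say $x$, takes infinitely many values on the orbit. So it takes an ordinary value $\ell+\ell^{-1}$ with $\ell^{2e}\neq1$. The group of matrices congruent to $1$ modulo $p^2$ is torsion free, so $\ell$ is not a root of unity. The orbit thus contains infinitely many points of this irreducible conic. The functions $y$ and $F_z$ are non-constant on it, so all but finitely many of these points are as claimed.

At $\gamma P$, the derivatives of the two flows are non-zero and tangent to the fibres of $x$ and of $y$. They are independent because $F_z\neq0$. By the inverse function theorem, the image of the map
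$$(n,n',\theta',P')\mapsto\bigl(\theta',\ P',\ \gamma^{-1}T_y^{en'}T_x^{en}\gamma P'\bigr)$$
contains all triples $(\theta',P',P'')$ near $(\theta,P,P)$ with $P',P''\in\cU_{\theta'}(\Z_p)$.

Choose a compact open subset $\Theta_p'\subset\Theta_p$ of measure at least $1-\varepsilon/M$. By compactness there is an $r_p$ such that, for $\theta\in\Theta'_p$, any two points of $\cU_\theta(\Z_p)$ congruent modulo $p^{r_p}$ are related by a map $\gamma^{-1}T_y^{en'}T_x^{en}\gamma$.

Approximate $n$ and $n'$ by integers which tend to $0$ in $\Z_q$ for all other primes $q\leq M$. In the limit, only the $p$-component of a point of $\mathbf A_M$ is moved. So $Q=\prod_{p\le M} p^{r_p}$ has the required property for all $\theta\in\Z^4$ lying in $\prod\Theta_p'$.
\end{proof}

\section{Integral points in congruence classes}

In this section $B=\sqrt H$. A \emph{quadrant} is one of the four sets $\{(X,Y,Z)\in\R^3:\pm X\geq2,\ \pm Z\geq2\}$. We look for integral points of size about $B$. As in \cite{BLS}, the second moment is computed by fixing two points and counting the surfaces through them.

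\begin{lem}\label{variance}
Let $L\geq2$ be an integer, and let $q_0,q_1$ be positive integers whose prime factors are exactly the primes up to $L$. Let $\theta_0\in\Z^4$ and $P_0\in\Z^3$. Assume that the polynomial $q_1^{-1}F_{\theta_0}(P_0+q_0\mathbf u)$ in $\mathbf u$ has integer coefficients, and has degree exactly one modulo each $p\leq L$. Put $\mathcal P=P_0+q_0\Z^3$ and $\mathcal T=\theta_0+q_1\Z^4$.

Then each quadrant contains a compact set $\mathcal K$ such that, among the $\theta\in\mathcal T$, the proportion for which $F_\theta$ has no zero in $\mathcal P\cap B\mathcal K$ is at most $32/L$.
\end{lem}

\begin{proof}
Let $w:\R^3\to[0,1]$ be smooth, with compact support $\mathcal K$ in the quadrant. Put
$$r(\theta)=\sum_{P\in\mathcal P,\ F_\theta(P)=0}w(P/B),\qquad\omega=q_1/q_0^3.$$
For $\theta=H\vartheta$ and $P=B\mathbf X$, with $\vartheta$ and $\mathbf X=(X,Y,Z)$ bounded, we have
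$$-B^{-3}F_\theta(P)=\phi_\vartheta(\mathbf X)+O(B^{-1}),\qquad\phi_\vartheta=XYZ+\vartheta_1X+\vartheta_2Y+\vartheta_3Z,$$
and the same estimate holds for derivatives. Let $\vartheta\in[-2,2]^4$. In the quadrant, the surface $\phi_\vartheta=0$ is the graph of a function $Y_\vartheta(X,Z)$ with $|Y_\vartheta|\leq4$. Writing $\delta$ for the Dirac distribution, put
$$I(\vartheta)=\int w\,\delta(\phi_\vartheta)\,d\mathbf X=\iint w(X,Y_\vartheta,Z)\,\frac{dX\,dZ}{|XZ+\vartheta_2|}.$$
This function is smooth. Without $w$ the integral diverges, so we can choose $w$ with $\omega I\geq L$ on $[-2,2]^4$.

For a smooth $W\geq0$ supported in $(-2,2)^4$, write $\langle g\rangle_W=(q_1/H)^4\sum_{\theta\in\mathcal T}W(\theta/H)g(\theta)$. We shall prove that, as $H\to\infty$,
\begin{equation}\label{moments}
\langle r\rangle_W\to\int W\omega I,\qquad\limsup\,\langle r^2\rangle_W\leq\Bigl(1+\frac1L\Bigr)\int W(\omega I)^2+\int W\omega I.
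\end{equation}
This implies the lemma. Indeed, take $W_0\leq1$ equal to $1$ on $[-1,1]^4$. Using (\ref{moments}) with $W_0/(\omega I)$ and $W_0/(\omega I)^2$, we find
$$\limsup\Bigl\langle\Bigl(\frac r{\omega I}-1\Bigr)^2\Bigr\rangle_{W_0}\leq\frac2L\int W_0\leq\frac{512}L ,$$
while $\mathcal T$ has asymptotically $16(H/q_1)^4$ elements with $|\theta|\leq H$.

Below, implied constants may depend on $q_0,q_1,w,W$. Put $v(P)=(x,y,z,1)$ and $G(P)=F_{\theta_0}(P)/q_1$, an integer for $P\in\mathcal P$. If $\theta=\theta_0+q_1\eta$, the equation $F_\theta(P)=0$ reads $v(P)\cdot\eta=G(P)$.

\smallskip

(1) \emph{The first moment.} For fixed $P$, the solutions $\theta\in\mathcal T$ form a translate of a lattice of rank $3$ and covolume $q_1^3\|v(P)\|$. It has a basis of length $O(B)=o(H)$. The sum of $W(\theta/H)$ over these solutions is therefore
$$q_1^{-3}H^4B^{-3}\Bigl(\int W(\vartheta)\,\delta(\phi_\vartheta(P/B))\,d\vartheta+o(1)\Bigr),$$
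uniformly in $P$. The sum over $P\in\mathcal P$ is a Riemann sum, and gives the first part of (\ref{moments}).

\smallskip

(2) \emph{Pairs of points.} Since $w\leq1$, the pairs $P=P'$ contribute at most $\langle r\rangle_W$ to $\langle r^2\rangle_W$. For $P\neq P'$, write $P'-P=g\mathbf u$ with $g\geq1$ and $\mathbf u$ primitive. The two equations for $\eta$ are soluble if and only if $g$ divides $G(P)-G(P')$. Put $\mathfrak g(P,P')=g$ in this case, and $\mathfrak g(P,P')=0$ otherwise.

When soluble, they define a translate of the lattice $\Lambda\subset\Z^4$ orthogonal to $v(P)$ and $(\mathbf u,0)$. These two vectors span a primitive sublattice. Hence, if $d$ is the distance from $P$ to the line $\R\mathbf u$,
$$\det\Lambda=\|v(P)\wedge v(P')\|/g=\|\mathbf u\|\sqrt{1+d^2}.$$
Let $\lambda$ be the length of a shortest non-zero vector of $\Lambda$; then $\lambda\ll B$. The usual estimate for lattice points in a plane shows that the sum of $W(\theta/H)$ over the $\theta\in\mathcal T$ with $F_\theta(P)=F_\theta(P')=0$ is
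\begin{equation}\label{pair}
\frac{\mathfrak g(P,P')}{q_1^2}\int W(\theta/H)\,\delta(F_\theta(P))\,\delta(F_\theta(P'))\,d\theta+O(H/\lambda).
\end{equation}
The main term is $O(H^2/\det\Lambda)$.

There are $O(H^3)$ pairs. If $\lambda\leq T$, then $P$ and $P'$ lie together on one of $O(T^4)$ affine planes, which leaves $O(T^4H^2)$ pairs. So the error terms in (\ref{pair}) add up to $O(H^4/T+T^4H^3)$. This is $o(H^4)$ for $T=H^{1/5}$.

\smallskip

(3) \emph{Degenerate pairs.} Fix $\varepsilon>0$. For given $\mathbf u$ and $D\geq1$, there are $O(BD^2)$ points $P$ with $d\leq D$. By dyadic summation, the sum of $1/\det\Lambda$ over them is $O(BD/\|\mathbf u\|)$.

We always have $d\ll B$ and $g\|\mathbf u\|\ll B$. So the main terms of the pairs with $g>1/\varepsilon$ add up to
$$\ll H^2\sum_{g>1/\varepsilon}\ \sum_{\|\mathbf u\|\ll B/g}\frac{B^2}{\|\mathbf u\|}\ll\varepsilon H^4.$$
If $\|P\times P'\|\leq\varepsilon B^2$, then $d\leq\varepsilon B^2/(g\|\mathbf u\|)$. For large $H$, the main terms of these pairs add up to
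$$\ll H^2\sum_{g\geq1}\ \sum_{\|\mathbf u\|\ll B/g}\frac{\varepsilon B^3}{g\|\mathbf u\|^2}\ll\varepsilon H^4 .$$

\smallskip

(4) \emph{The remaining pairs.} Let $n=\lfloor1/\varepsilon\rfloor!$. When $g\leq1/\varepsilon$, the number $\mathfrak g(P,P')$ is equal to
$$\mathfrak g_n(P,P')=\sum_{\substack{q\mid n\\ P\equiv P'\ (q)}}\ \sum_{j\in(\Z/q)^\times}e^{2\pi ij(G(P)-G(P'))/q}.$$
The function $\mathfrak g_n$ is periodic on $\mathcal P^2$. It is non-negative, being a sum over all characters of $\Z/\gcd(g,n)$.

We compute its mean. If $q$ is prime to $q_1$, then $P\equiv P'$ implies $G(P)\equiv G(P')$ modulo $q$, so the term of index $q$ has mean $\varphi(q)/q^3$. Suppose next that a prime $p\leq L$ divides $q$. Translating $P'$ by $q_0(q/p)\mathbf h$, with $\mathbf h\in\Z^3$, preserves its class modulo $q$. By hypothesis it changes $G(P')$, modulo $q$, by $q/p$ times a linear form in $\mathbf h$ which is non-zero modulo $p$. So this term has mean zero. The mean of $\mathfrak g_n$ is thus at most $1+\sum_{q>L}q^{-2}\leq1+1/L$.

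When $\|P\times P'\|\geq\varepsilon B^2$, the integral in (\ref{pair}) equals
$$H^4B^{-6}\Bigl(\int W(\vartheta)\,\delta(\phi_\vartheta(P/B))\,\delta(\phi_\vartheta(P'/B))\,d\vartheta+o(1)\Bigr),$$
uniformly. The last integral is a continuous non-negative function of $(P/B,P'/B)$ wherever these two vectors are independent. Passing to Riemann sums and using Fubini's theorem, we see that the remaining pairs contribute at most $(1+1/L)\int W(\omega I)^2+o(1)$ to $\langle r^2\rangle_W$. Letting $\varepsilon\to0$ proves (\ref{moments}).
\end{proof}

\begin{lem}\label{singular}
Let $\mathcal K$ be a compact subset of the union of the quadrants, and $M$ a positive integer. The proportion of $\theta$ for which some point of $\cU_\theta(\Z)\cap B\mathcal K$ is singular modulo a prime $p>M$ is at most $1/M$.
\end{lem}

\begin{proof}
Let $P\in\cU_\theta(\Z_p)$ be singular modulo $p$, and let $P_1\equiv P\pmod p$. Then $P_1$ determines $(a,b,c)$ modulo $p$, and $F_\theta(P_1)\equiv0\pmod{p^2}$. There are $p^3$ classes $P_1$, so $\theta$ lies in a periodic set of density at most $p^3\cdot p^{-5}=p^{-2}$. For fixed $T$, the primes $M<p\leq T$ thus account for a proportion at most $1/M$.

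Let $p>T$. For $P\in B\mathcal K$ and $H$ large, $F_y=2y-xz-b$ is non-zero and is $O(H)$, so $p\ll H$. Given $P$ and $p$, there are $O(H^2/p^2)$ choices for $(a,b)$. Since $|m|\leq H$ and $|z|\geq2B$, the equation confines $c$ to an interval of length $O(B)$, and then determines $m$. The number of $\theta$ concerned is
$$\ll B^3\sum_{p>T}\frac{H^2}{p^2}\Bigl(1+\frac Bp\Bigr)\ll H^{7/2}+H^4/T^2.$$
Now let $T\to\infty$.
\end{proof}

\begin{prop}\label{points}
Let $M\geq p_0$ be an integer, and let $Q$ have all its prime factors at most $M$. Outside a set of parameters of proportion at most $3/M$, every $Q$-cell contains a point of $\cU_\theta(\Z)$ which is non-singular modulo all primes $p>M$.
\end{prop}

\begin{proof}
Put $L=128Q^3M$. Choose a compact open subset $\Theta\subset\prod_{p\leq L}\Z_p^4$, of measure at least $1-1/M$, over which the surfaces $U_\theta$ are smooth. For $P\in\cU_\theta(\Z_p)$, let $\nu_p(P)$ be the least valuation of $F_x,F_y,F_z$ at $P$. By compactness, $\nu_p(P)\leq\nu$ for some constant $\nu$, all $\theta\in\Theta$ and all $p\leq L$. Choose a multiple $q_1$ of $Q\prod_{p\leq L}p^{2\nu+1}$, with no further prime factors, such that $\Theta$ is a union of classes modulo $q_1$.

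Fix one of these classes $\mathcal T$. Consider a class $\mathcal C\in(\Z/Q)^3$ which contains a point of $\prod_{p\leq M}\cU_{\theta_0}(\Z_p)$ for some $\theta_0\in\mathcal T$. By Lemma \ref{local}, this point extends to a family $(P_p)_{p\leq L}$. Choose $P_0\in\Z^3$ congruent to this family modulo $q_1$, and put $q_0=q_1\prod_{p\leq L}p^{-\nu_p(P_p)}$.

Then $Q$ divides $q_0$, and $q_0^2/q_1$ is an integer divisible by every $p\leq L$. By Taylor's formula, the hypothesis of Lemma \ref{variance} holds.

Apply that lemma to each such $\mathcal C$ and each quadrant. There are at most $4Q^3$ choices, so the proportion of exceptions in $\mathcal T$ is at most $128Q^3/L=1/M$. Let $\mathcal K$ be the union of the finitely many compact sets obtained as $\mathcal T$ varies. Proposition \ref{real} shows that, outside a set of proportion $2/M$, every $Q$-cell contains an integral point lying in $B\mathcal K$. Lemma \ref{singular} completes the proof.
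\end{proof}

\section{Strong approximation almost always holds}

\begin{thm}\label{final}
Let $S$ be a finite set of primes. For all $\theta\in\Z^4$ outside a set of density zero, the points of $\cU_\theta(\Z)$ which are non-singular modulo every $p\notin S$ are dense in
\begin{equation}\label{space}
\pi_0(U_\theta(\R))\times\prod_{p\in S}\cU_\theta(\Z_p)\times\prod_{p\notin S}\cV_\theta(\Z_p).
\end{equation}
\end{thm}

\begin{proof}
Let $\varepsilon>0$. Since $\cZ$ has codimension at least $2$, Ekedahl's sieve \cite{Ek} shows that the proportion of $\theta$ which reduce into $\cZ$ modulo some prime $p>M$ tends to $0$ as $M\to\infty$. Choose an integer $M$ for which this proportion is at most $\varepsilon$, and which exceeds $p_0$, $3/\varepsilon$ and the primes of $S$. Choose $Q$ by Proposition \ref{small}. Outside a set of proportion at most $3\varepsilon$, the conclusions of Corollary \ref{product}, Proposition \ref{small} and Proposition \ref{points} all hold.

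For such a $\theta$, consider the integral points which are non-singular modulo all $p>M$. They form a $\Gamma$-stable subset of $\mathbf A_M\times\mathbf A^M$. By Corollary \ref{product}, its closure is $Y\times\mathbf A^M$ for a closed $\Gamma$-stable set $Y\subset\mathbf A_M$. By Proposition \ref{small}, $Y$ is a union of $Q$-cells. By Proposition \ref{points}, it meets every $Q$-cell. Hence $Y=\mathbf A_M$.

The space (\ref{space}) is open in $\mathbf A_M\times\mathbf A^M$, so the conclusion holds for $\theta$. The exceptional set therefore has upper density at most $3\varepsilon$, for every $\varepsilon>0$.
\end{proof}

Theorem \ref{main} is the case $S=\emptyset$. For Corollary \ref{hasse}, take $S=\{2,3\}$. If $\cU_\theta$ has integral points everywhere locally, then (\ref{space}) is non-empty by Lemma \ref{local}.

\begin{rem}\label{sqfree}
The proof of Lemma \ref{singular} shows that, for each $p$, the parameters with $\cU_\theta(\Z_p)\neq\cV_\theta(\Z_p)$ have density at most $p^{-2}$. One expects the union of these sets over $p>M$ to have density tending to $0$ as $M\to\infty$. This is a tail estimate of the kind needed to count squarefree values of the discriminant of (\ref{eq}), and we have not proved it. Together with Theorem \ref{final}, it would give Theorem \ref{main} for the models $\cU_\theta$ themselves.
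\end{rem}

\begin{rem}
The failure of strong approximation in \cite{CTWX} is detected at the finite orbits $\{(\pm\sqrt m,0,0)\}$ and their permutations. Because of these orbits, the whole Markoff line lies in $\cZ$. Off $\cZ$ no such failure occurs. Indeed, if $\theta\notin\cZ(\Q)$, and if $U_\theta$ is smooth and has an integral point, then Corollary \ref{product} shows that the orbit of this point is dense in $\prod_{p>M}\cU_\theta(\Z_p)$ for large $M$.
\end{rem}

\section{Appendix: the real components}

\begin{prop}\label{real}
Assume that $U_\theta$ is smooth, that $|\theta|\leq H$, and that $|\theta|$ exceeds a suitable absolute constant. For each connected component of $U_\theta(\R)$ there is a quadrant $\Omega$ such that the component contains every point of $U_\theta(\R)\cap\sqrt H\,\Omega$ with $|y|\leq H$.
\end{prop}

\begin{proof}
Write the equation as
$$y^2-(xz+b)y+(x^2+z^2-ax-cz-m)=0.$$
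If $|x|,|z|\geq2\sqrt H$, then $|xz+b|\geq\frac34|xz|\geq3H$, and the constant term is $O(x^2z^2/\sqrt H)$. So there are two real roots, of distinct absolute values, and the larger one exceeds $H$ in absolute value. For each choice of the signs of $x$ and $z$, the smaller root defines a connected sheet of $U_\theta(\R)$. We must show that every component meets one of these four sheets.

A compact component encloses a critical point of $F_\theta$. If the component lay in $[-2,2]^3$, this would bound $a,b,c$, and then $m$. So every component has a point with some coordinate of absolute value greater than $2$. By Lemma \ref{conic}(i), the fibre of that coordinate is a hyperbola or a pair of crossing real lines. Both other coordinates are unbounded on each connected piece of it. Hence the component has a point with $x=\ell+\ell^{-1}$, where $\ell$ is real and $|\ell|>1$.

The piece of the fibre over $x$ through this point has an end along which $|z|\to\infty$ and $y/z\to\ell^{-1}$. Far out on this end, $y$ is the smaller root. Fix such a $z$, with $|z|$ very large, and increase $|x|$ until it is at least $2\sqrt H$. Along the way, $xz+b$ does not vanish, and the discriminant $(x^2-4)z^2+O_H(|z|)$ stays positive. So the smaller root varies continuously, and we arrive on one of the four sheets.
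\end{proof}

\begin{thebibliography}{CTWX}

\bibitem[BGS]{BGS} J. Bourgain, A. Gamburd and P. Sarnak, Strong approximation and Diophantine properties of Markoff triples, J. Amer. Math. Soc. (2026).

\bibitem[BLS]{BLS} T. Browning, P. Le Boudec and W. Sawin, The Hasse principle for random Fano hypersurfaces, Ann. of Math. {\bf 197} (2023), 1115--1203.

\bibitem[CJ]{CJ} S. Cantat and S. U. Jang, Orbits of automorphism groups of affine surfaces over $p$-adic fields, arXiv:2410.08579.

\bibitem[CL]{CL} S. Cantat and F. Loray, Dynamics on character varieties and Malgrange irreducibility of Painlev\'e VI equation, Ann. Inst. Fourier {\bf 59} (2009), 2927--2978.

\bibitem[Ch1]{Ch1} W. Y. Chen, Nonabelian level structures, Nielsen equivalence, and Markoff triples, Ann. of Math. {\bf 199} (2024), 301--443.

\bibitem[Ch2]{Ch2} W. Y. Chen, Stable reduction and large Nielsen orbits on generalized Markoff surfaces, arXiv:2610.16407.

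\bibitem[CTWX]{CTWX} J.-L. Colliot-Th\'el\`ene, D. Wei and F. Xu, Brauer-Manin obstruction for Markoff surfaces, Ann. Sc. Norm. Super. Pisa Cl. Sci. {\bf 21} (2020), 1257--1313.

\bibitem[Da]{Dao} Q.-D. Dao, Brauer-Manin obstruction for Markoff-type cubic surfaces, J. Number Theory {\bf 254} (2024), 65--102.

\bibitem[De]{De} P. Deligne, Le groupe fondamental de la droite projective moins trois points, in \emph{Galois groups over $\Q$}, MSRI Publ. {\bf 16}, Springer, 1989, 79--297.

\bibitem[Ek]{Ek} T. Ekedahl, An infinite version of the Chinese remainder theorem, Comment. Math. Univ. St. Paul. {\bf 40} (1991), 53--59.

\bibitem[GS]{GS} A. Ghosh and P. Sarnak, Integral points on Markoff type cubic surfaces, Invent. Math. {\bf 229} (2022), 689--749.

\bibitem[IN]{IN} Y. Ihara and H. Nakamura, On deformation of maximally degenerate stable marked curves and Oda's problem, J. reine angew. Math. {\bf 487} (1997), 125--151.

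\bibitem[Ja]{Ja} S. U. Jang, Residual transitivity implies minimality for Markoff surfaces over $p$-adic integers, by means of $p$-adic flows, arXiv:2502.18976.

\bibitem[Ji]{Ji} M. Jimbo, Monodromy problem and the boundary condition for some Painlev\'e equations, Publ. Res. Inst. Math. Sci. {\bf 18} (1982), 1137--1161.

\bibitem[KN]{KN} N. Kingsbury-Neuschotz, Strong approximation for the relative character variety of the four-times punctured sphere, arXiv:2603.04096.

\bibitem[La]{La} M. Laurent, \'Equations diophantiennes exponentielles, Invent. Math. {\bf 78} (1984), 299--327.

\bibitem[LM]{LM} D. Loughran and V. Mitankin, Integral Hasse principle and strong approximation for Markoff surfaces, Int. Math. Res. Not. (2021), 14086--14122.

\bibitem[LT]{LT} O. Lisovyy and Y. Tykhyy, Algebraic solutions of the sixth Painlev\'e equation, J. Geom. Phys. {\bf 85} (2014), 124--163.

\bibitem[Ma]{Ma} D. E. Martin, Markoff triples and Nielsen equivalence in $\mathrm{SL}_2(\F_p)$, arXiv:2510.07577.

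\bibitem[Mi]{Mi} H. Mishra, Integral Hasse principle for Markoff type cubic surfaces, with an appendix by V. Y. Wang, arXiv:2408.06846.

\bibitem[MP]{MP} C. Meiri and D. Puder, The Markoff group of transformations in prime and composite moduli, Duke Math. J. {\bf 167} (2018), 2679--2720.

\bibitem[We]{We} A. Weil, Jacobi sums as ``Gr\"ossencharaktere'', Trans. Amer. Math. Soc. {\bf 73} (1952), 487--495.

\end{thebibliography}

\end{document}
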